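\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Twisted graphs of bounded Shannon capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entanglement-assisted Shannon capacity of a graph is not bounded by any function of its Shannon capacity. First, we recall how a bicharacter of a finite abelian group can twist a graph into another classical graph. Secondly, we build bicharacters from a polynomial ring of characteristic two. For every $t$, this gives two quantum isomorphic graphs of entanglement-assisted capacity $t$, whose Shannon capacities are $t$ and less than $7$. Hence there are classical channels that carry less than three bits per use with zero error, but arbitrarily many once entanglement is shared. Thirdly, we find similar examples among cube-like graphs.
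\end{abstract}

\maketitle
\section*{Introduction}

Zero-error information theory starts with Shannon \cite{Sha56}. He described a noisy channel by the graph $G$ of confusable inputs and showed that the best error-free rate is $\log_2\Theta(G)$ bits per use, where $\Theta(G)$ is now called the Shannon capacity of $G$. Cubitt, Leung, Matthews and Winter \cite{CLMW10} discovered that shared entanglement can increase the number of messages sent in one use of a channel. The corresponding asymptotic quantity is the \emph{entanglement-assisted Shannon capacity} $\Theta^*(G)$. It lies between $\Theta(G)$ and the Lov\'asz number $\vartheta(G)$ \cite{Bei10,DSW13}. That the latter bound can be strict was shown only recently \cite{EA26}; see also \cite{MD26}.

We are concerned with the other bound: how much larger than $\Theta$ can $\Theta^*$ be? The first separation is due to Leung, Man\v cinska, Matthews, Ozols and Roy \cite{LMM12}, who found a graph with $\Theta=7$ and $\Theta^*=9$. Infinite families were given by Bri\"et, Buhrman and Gijswijt \cite{BBG13} and by Bri\"et, Buhrman, Laurent, Piovesan and Scarpa \cite{BBL15}. In all these works, entanglement is shown to multiply the rate in bits by a bounded factor. As far as we know, it has remained open whether $\Theta^*$ is bounded by some function of $\Theta$. The analogous question for chromatic numbers was answered negatively by Ciardo and Mottet \cite{CM26}. For capacities there is the additional difficulty that all powers of the graph have to be controlled at once.

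Our main result, Theorem~\ref{T.main}, says that no such function exists. For every $t\ge2$, we construct quantum isomorphic graphs $G$ and $\breve G$ such that
$$\Theta(G)=t,\qquad \Theta(\breve G)<7,\qquad \Theta^*(\breve G)=t.$$
The entangled code for $\breve G$ needs only a single use of the channel and a maximally entangled state.

The method comes from the theory of quantum graphs. Gromada \cite[Section~5]{Gro22} twists Cayley graphs of a finite abelian group by a bicharacter and obtains quantum graphs that are quantum isomorphic to the original ones. This is an instance of a construction of Musto, Reutter and Verdon \cite{MRV19}, which can also produce classical graphs. We start with a graph that has a large independent set. After twisting, this set survives as an entangled code, whatever the bicharacter is. We then choose the bicharacter so that the twisted graph has a matrix of small rank over $\F_2$.

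Sections \ref{sec.cap} and \ref{sec.twist} collect known material. In the former, we define the capacities and recall the fractional Haemers bound. In the latter, we describe the twist in the form we need, including all proofs.

The new construction is in Section~\ref{sec.ring}. The signs created by the twist are quadratic expressions. In a polynomial ring of characteristic two, squaring is additive but far from surjective, and this allows us to prescribe all the signs independently. In Section~\ref{sec.main}, we use this freedom to prove the main theorem. We also give a channel for which entanglement raises the zero-error capacity from less than three bits up to the ordinary capacity $\log_2t$.

Finally, in Section~\ref{sec.cube}, we show that both graphs can be taken to be Cayley graphs of an elementary abelian $2$-group, with the constant $9$ in place of $7$.

\subsection*{Notation}
Graphs are finite and simple. Two vertices are \emph{distinguishable} if they are distinct and non-adjacent. So, a pair of vertices is of exactly one of three \emph{types}: equal, adjacent, or distinguishable. The independence number is denoted by $\alpha$. For a vector space $Y$ over $\F_2$, we write $Y^*$ for its dual. A breve marks a twisted object.

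\section{Graphs and their capacities}
\label{sec.cap}

\subsection{Shannon capacity}

Let $G$ be a graph with vertex set $V$. Its \emph{strong power} $G^n$ has vertex set $V^n$, and two tuples are distinguishable if and only if they are distinguishable in at least one coordinate.

\begin{defn}
The \emph{Shannon capacity} of $G$ is $\Theta(G):=\sup_n\alpha(G^n)^{1/n}$.
\end{defn}

\begin{defn}
Let $M=(M_{uv})_{u,v\in V}$ be a block matrix over a field, with blocks of size $d\times d$. We say that $M$ \emph{fits} $G$ if every $M_{vv}$ is invertible and $M_{uv}=0$ whenever $u$ and $v$ are distinguishable.
\end{defn}

The following bound is due to Haemers \cite{Hae79} for $d=1$. For general $d$, see Blasiak \cite{Bla13} and Bukh and Cox \cite{BC19}. The separations in \cite{LMM12,BBG13,BBL15} rely on the case $d=1$, whereas we will need large blocks.

\begin{lem}\label{L.Haemers}
If $M$ fits $G$ and has blocks of size $d$, then $\Theta(G)\le(\rank M)/d$.
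\end{lem}
\begin{proof}
The block of $M^{\otimes n}$ at the position $(\mathbf u,\mathbf v)$ is $M_{u_1v_1}\otimes\cdots\otimes M_{u_nv_n}$. Hence, the submatrix indexed by an independent set $S$ of $G^n$ is block diagonal with invertible blocks of size $d^n$. It follows that $|S|\,d^n\le(\rank M)^n$.
\end{proof}

\subsection{Entanglement-assisted capacity}

\begin{defn}[\cite{CLMW10,BBL15}]\label{D.ent}
We denote by $\alpha^*(G)$ the largest $s$ for which there are a density matrix $\rho$ and positive semidefinite matrices $\rho_{i,v}$, $1\le i\le s$, $v\in V$, such that
\begin{enumerate}
\item $\sum_v\rho_{i,v}=\rho$ for every $i$,
\item $\rho_{i,u}\rho_{j,v}=0$ whenever $i\ne j$ and $u,v$ are not distinguishable.
\end{enumerate}
The \emph{entanglement-assisted Shannon capacity} is $\Theta^*(G):=\sup_n\alpha^*(G^n)^{1/n}$.
\end{defn}

To transmit the message $i$, the sender measures her half of an entangled state and feeds the outcome $v$ into the channel. The receiver is left with the unnormalized state $\rho_{i,v}$. By condition (2), this state and the channel output together determine $i$.

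Clearly $\alpha\le\alpha^*$. By \cite{Bei10,DSW13}, we have $\Theta^*\le\vartheta$, and by \cite{Lov79}, $\vartheta$ is at most the number of cliques needed to cover the vertices. Thus, if $V$ is covered by $t$ cliques, then
\begin{equation}\label{eq.sandwich}
\alpha(G)\le\Theta(G)\le\Theta^*(G)\le t,\qquad \alpha^*(G)\le\Theta^*(G)\le t.
\end{equation}

\subsection{Quantum isomorphisms}

\begin{defn}[\cite{AMR19}]
Graphs $G$ and $H$ are \emph{quantum isomorphic} if there are orthogonal projections $U_{v,w}$, $v\in V(G)$, $w\in V(H)$, on a non-zero finite-dimensional Hilbert space such that
\begin{enumerate}
\item $\sum_wU_{v,w}=1$ for every $v$ and $\sum_vU_{v,w}=1$ for every $w$,
\item $U_{v,w}U_{v',w'}=0$ unless the pairs $v,v'$ and $w,w'$ have the same type.
\end{enumerate}
\end{defn}

\section{Twisting by a bicharacter}
\label{sec.twist}

\subsection{The twisted graph}

Let $\Gamma$ be a finite-dimensional vector space over $\F_2$ and let $b\colon\Gamma\times\Gamma\to\F_2$ be bilinear, so that $(-1)^b$ is a bicharacter. The twisted algebra $C(\breve\Gamma)$ of \cite[Section~5]{Gro22} has a basis of unitaries $\breve\tau_\mu$, $\mu\in\Gamma$, with
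$$\breve\tau_\mu\breve\tau_\nu=(-1)^{b(\mu,\nu)}\breve\tau_{\mu+\nu},\qquad\breve\tau_0=1.$$
We realize it on $l^2(\Gamma)$ by the signed permutation matrices $\breve\tau_\mu\delta_\nu=(-1)^{b(\mu,\nu)}\delta_{\mu+\nu}$.

\begin{defn}\label{D.data}
\emph{Twisting data} over $(\Gamma,b)$ consist of a finite-dimensional $\F_2$-vector space $Y$, a \emph{base graph} $B$ with vertex set $I$, and the following.
\begin{enumerate}
\item For every $i\in I$, a linear map $\iota_i\colon Y\to\Gamma$ and a function $q_i\colon Y\to\F_2$ such that
\begin{equation}\label{eq.polar}
q_i(y+y')+q_i(y)+q_i(y')=b(\iota_iy,\iota_iy')\qquad\text{for all }y,y'\in Y.
\end{equation}
\item For every edge $ij$ of $B$, a subspace $Y_{ij}=Y_{ji}\subseteq Y$ on which $\iota_i$ and $\iota_j$ coincide.
\end{enumerate}
\end{defn}

\begin{defn}\label{D.graphs}
Given twisting data, we define a graph $G$ and its \emph{twist} $\breve G$, both with vertex set $I\times Y^*$. The vertices $(i,\omega)$ and $(j,\omega')$ are
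\begin{itemize}
\item distinguishable in $G$ if $ij$ is an edge of $B$ and $\omega+\omega'=0$ on $Y_{ij}$,
\item distinguishable in $\breve G$ if $ij$ is an edge of $B$ and $\omega+\omega'=q_i+q_j$ on $Y_{ij}$.
\end{itemize}
All remaining pairs of distinct vertices are adjacent.
\end{defn}

In particular, every fibre $\{i\}\times Y^*$ is a clique in both graphs. With a vertex $(i,\omega)$ we associate the operator
\begin{equation}\label{eq.proj}
p_{i,\omega}:=\frac1{|Y|}\sum_{y\in Y}(-1)^{\omega(y)+q_i(y)}\breve\tau_{\iota_iy}\in C(\breve\Gamma).
\end{equation}

\begin{lem}\label{L.proj}
The following holds.
\begin{enumerate}
\item For fixed $i$, the operators $p_{i,\omega}$ are mutually orthogonal projections with sum $1$.
\item If $ij$ is an edge of $B$ and $p_{i,\omega}p_{j,\omega'}\ne0$, then $\omega+\omega'=q_i+q_j$ on $Y_{ij}$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq.polar}, the map $y\mapsto(-1)^{q_i(y)}\breve\tau_{\iota_iy}$ is a unitary representation of the group $Y$. The operators \eqref{eq.proj} are its isotypic projections. This proves (1) and shows that
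$$p_{i,\omega}\breve\tau_{\iota_iy}=\breve\tau_{\iota_iy}p_{i,\omega}=(-1)^{\omega(y)+q_i(y)}p_{i,\omega}.$$
For (2), take $y\in Y_{ij}$ and put $\mu:=\iota_iy=\iota_jy$. Evaluating $p_{i,\omega}\breve\tau_\mu p_{j,\omega'}$ in two ways, we get
$$(-1)^{\omega(y)+q_i(y)}p_{i,\omega}p_{j,\omega'}=(-1)^{\omega'(y)+q_j(y)}p_{i,\omega}p_{j,\omega'}.$$
Since the product is non-zero, the two signs agree.
\end{proof}

\begin{prop}\label{P.twist}
The graphs $G$ and $\breve G$ are quantum isomorphic. If $B$ contains a clique of size $t$, then $\alpha(G)\ge t$ and $\alpha^*(\breve G)\ge t$. If $B$ is the complete graph on $t$ vertices, then
$$\Theta(G)=\Theta^*(G)=\Theta^*(\breve G)=t.$$
\end{prop}
\begin{proof}
For a vertex $(i,\omega)$ of $\breve G$ and a vertex $(j,\eta)$ of $G$, put
$$U_{(i,\omega),(j,\eta)}:=\delta_{ij}\,p_{i,\omega+\eta}.$$
By Lemma~\ref{L.proj}(1), all rows and columns sum to $1$. Suppose that $p_{i,\omega+\eta}p_{j,\omega'+\eta'}\ne0$. We compare the pair $(i,\omega),(j,\omega')$ in $\breve G$ with the pair $(i,\eta),(j,\eta')$ in $G$.

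If $i=j$, then $\omega+\eta=\omega'+\eta'$, so both pairs are equal or both are adjacent. If $i\ne j$ and $ij$ is not an edge of $B$, then both are adjacent. If $ij$ is an edge, then Lemma~\ref{L.proj}(2) gives
$$(\omega+\omega')+(\eta+\eta')=q_i+q_j\qquad\text{on }Y_{ij}.$$
So, one pair is distinguishable if and only if the other one is. This proves the first claim.

Let $I_0\subseteq I$ be a clique of size $t$. Then $I_0\times\{0\}$ is independent in $G$. For $\breve G$, we use $I_0$ as the set of messages and put $\rho:=1/|\Gamma|$ and $\rho_{i,(j,\omega)}:=\delta_{ij}\,p_{i,\omega}/|\Gamma|$. The two conditions of Definition~\ref{D.ent} are the two parts of Lemma~\ref{L.proj}.

Finally, if $I=I_0$, then the $t$ fibres cover both graphs and we apply \eqref{eq.sandwich}.
\end{proof}

\subsection{Relation to earlier constructions}

The group $\Gamma^*$ acts on $G$ by the automorphisms $(i,\omega)\mapsto(i,\omega+\chi\circ\iota_i)$. If $\iota_i$ is injective, the functions on the $i$-th fibre form the group algebra of $\iota_i(Y)$. Twisting replaces it with the span of the elements $\breve\tau_{\iota_iy}$.

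In \cite[Section~5]{Gro22}, the group acts freely and transitively, so the whole algebra $C(\breve\Gamma)$ appears and the twisted graph is in general a quantum one. Here, condition \eqref{eq.polar} keeps each fibre commutative, and the twist only shows up in the way the fibres are joined. Classical twists of this kind were studied in \cite{MRV19}. One can also view $G$ and $\breve G$ as the graphs attached in \cite{AMR19} to a homogeneous and an inhomogeneous linear system.

\section{Twisting over a polynomial ring}
\label{sec.ring}

\subsection{Independence over squares}

From now on, we fix $t\ge2$ and put
$$k:=\lceil\log_2t\rceil,\qquad m:=2k,\qquad R:=\F_2[x_1,\dots,x_m].$$
We denote by $R_n$ the space of polynomials of degree at most $n$ in each variable. So, $\dim R_n=(n+1)^m$ and $R_nR_{n'}\subseteq R_{n+n'}$. The \emph{parity} of a monomial is its vector of exponents modulo two, which is an element of $\F_2^m$.

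Choose distinct elements $a_1,\dots,a_t$ of the field $\F_{2^k}$. We identify $\F_{2^k}^2$ with $\F_2^m$ linearly and put $\pi_i:=(a_i,a_i^3)$. The sums $\pi_i+\pi_j$, $i<j$, are non-zero and pairwise distinct. Indeed, $s:=a_i+a_j$ is non-zero and $a_i^3+a_j^3=s(s^2+a_ia_j)$. Hence, $\pi_i+\pi_j$ determines the sum and the product of $a_i,a_j$, and so it determines the set $\{i,j\}$.

Let $z_i\in R_1$ be the square-free monomial of parity $\pi_i$. We define
$$T_{ij}:=(z_i+z_j)^2(z_i^2+z_iz_j+z_j^2).$$

\begin{lem}\label{L.psi}
Let $\lambda_{ij}\colon R\to\F_2$, $i<j$, be arbitrary linear functionals. Then there is a linear functional $\psi\colon R\to\F_2$ such that
$$\psi(\gamma^2T_{ij})=\lambda_{ij}(\gamma)\qquad\text{for all $i<j$ and all $\gamma\in R$.}$$
\end{lem}
\begin{proof}
Since squaring is additive, the map
$$\Phi\colon\bigoplus_{i<j}R\to R,\qquad(\gamma_{ij})\mapsto\sum_{i<j}\gamma_{ij}^2T_{ij}$$
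is $\F_2$-linear. We claim that it is injective. We have
$$\gamma^2T_{ij}=\bigl(\gamma(z_i+z_j)^2\bigr)^2+\bigl(\gamma(z_i+z_j)\bigr)^2z_iz_j.$$
All monomials of a square have parity zero. So, the first summand has parity zero and the second one has parity $\pi_i+\pi_j$. As these parities are non-zero and distinct, the part of $\Phi((\gamma_{ij}))$ of parity $\pi_i+\pi_j$ is exactly $\gamma_{ij}^2(z_i+z_j)^2z_iz_j$. It vanishes only for $\gamma_{ij}=0$, because $R$ is a domain and $z_i\ne z_j$. This proves the claim.

We can therefore define $\psi$ on the image of $\Phi$ by $\psi(\Phi((\gamma_{ij}))):=\sum_{i<j}\lambda_{ij}(\gamma_{ij})$ and extend it linearly to $R$.
\end{proof}

\begin{rem}
The lemma has no analogue over a finite field of characteristic two. There, every element has a square root and $\psi(\gamma^2T_{ij})=\psi'(\gamma\sqrt{T_{ij}})$ for a single functional $\psi'$. Linear independence over squares in characteristic two is also the mechanism behind the anisotropy theorem of Papadakis and Petrotou \cite{PP20}.
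\end{rem}

\subsection{The bicharacter}\label{secc.bichar}

For $w,y\in R^3$, we use the dot product $w\cdot y$ and put
\begin{align*}
w\times y&:=(w_2y_3+w_3y_2,\;w_1y_3+w_3y_1,\;w_1y_2+w_2y_1),\\
Q(w,y)&:=w_1y_2y_3+w_2y_1y_3+w_3y_1y_2.
\end{align*}
Both expressions are additive in $w$.

\begin{lem}\label{L.cross}
For $w,y,y',e\in R^3$ and $\gamma,\kappa\in R$, we have
\begin{enumerate}
\item $Q(w,y+y')+Q(w,y)+Q(w,y')=y\cdot(w\times y')$,
\item $(\kappa e)\times(\gamma e)=0$ and $Q(\kappa e,\gamma e)=\gamma^2\kappa\,e_1e_2e_3$.
\end{enumerate}
\end{lem}
\begin{proof}
Both sides of (1) are equal to
$$w_1(y_2y_3'+y_3y_2')+w_2(y_1y_3'+y_3y_1')+w_3(y_1y_2'+y_2y_1').$$
In (2), each coordinate of the cross product is a sum of two equal terms, and $Q(\kappa e,\gamma e)$ is a sum of three equal terms.
\end{proof}

Now fix $N\in\N$ and a linear functional $\psi\colon R\to\F_2$. We put
$$Y:=(R_{2N+4})^3,\qquad\Gamma:=(R_{2N+7})^3\oplus(R_{2N+7})^3,\qquad b\bigl((y,h),(y',h')\bigr):=\psi(y\cdot h').$$
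For $w\in(R_3)^3$, we define $\iota_w\colon Y\to\Gamma$ and $q_w\colon Y\to\F_2$ by
$$\iota_w(y):=(y,w\times y),\qquad q_w(y):=\psi(Q(w,y)).$$
With $\F_2$ in place of the spaces $R_n$, the images of $\iota_w$ would be the stabilizer groups of three-qubit graph states. The signs appearing below are of the same origin as those in Mermin's pentagram \cite{Mer93}.

Finally, we define
$$c_i:=(z_i,z_i^2,z_i^3)\in(R_3)^3,\qquad e_{ij}:=(1,\;z_i+z_j,\;z_i^2+z_iz_j+z_j^2)\in(R_2)^3.$$
Here, we allow $i=j$. Note that $e_{ij}=e_{ji}$ and $c_i+c_j=(z_i+z_j)e_{ij}$.

\begin{prop}\label{P.data}
Every pair $\iota_w,q_w$ satisfies \eqref{eq.polar}. Suppose that $w,w'\in(R_3)^3$ satisfy $w+w'=c_i+c_j$ with $i\ne j$, and that $y=\gamma e_{ij}$ with $\gamma\in R_{2N+2}$. Then
$$\iota_w(y)=\iota_{w'}(y),\qquad q_w(y)+q_{w'}(y)=\psi(\gamma^2T_{ij}).$$
\end{prop}
\begin{proof}
The first claim follows by applying $\psi$ to Lemma~\ref{L.cross}(1). For the second one, we use Lemma~\ref{L.cross}(2) with $e=e_{ij}$ and $\kappa=z_i+z_j$. It gives $(w+w')\times y=0$ and
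\[Q(w,y)+Q(w',y)=Q(\kappa e,\gamma e)=\gamma^2(z_i+z_j)^2(z_i^2+z_iz_j+z_j^2)=\gamma^2T_{ij}.\qedhere\]
\end{proof}

\section{Bounding the capacity of the twist}
\label{sec.main}

\subsection{The main theorem}\label{secc.main}

Let $\lambda\colon R\to\F_2$ be the functional that returns the coefficient of $(x_1\cdots x_m)^N$. Every monomial $f\in R_N$ has a unique complementary monomial $g\in R_N$ with $\lambda(fg)=1$. Hence, the matrix $(\lambda(fg))_{f,g}$ indexed by the monomials of $R_N$ is a permutation matrix.

By Lemma~\ref{L.psi}, we can choose $\psi$ such that $\psi(\gamma^2T_{ij})=\lambda(\gamma)$ for all $i<j$ and $\gamma\in R$. Take $\Gamma$, $b$ and $Y$ as in Section~\ref{secc.bichar}. Let $B$ be the complete graph on $\{1,\dots,t\}$ and put
$$\iota_i:=\iota_{c_i},\qquad q_i:=q_{c_i},\qquad Y_{ij}:=\{\gamma e_{ij}\mid\gamma\in R_{2N}\}.$$
By Proposition~\ref{P.data}, these are twisting data. We denote the resulting graphs by $G_{t,N}$ and $\breve G_{t,N}$. Explicitly, $(i,\omega)$ and $(j,\omega')$ are distinguishable in $\breve G_{t,N}$ if and only if $i\ne j$ and
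\begin{equation}\label{eq.dist}
\omega(\gamma e_{ij})+\omega'(\gamma e_{ij})=\lambda(\gamma)\qquad\text{for all }\gamma\in R_{2N}.
\end{equation}

\begin{prop}\label{P.rank}
There is a matrix over $\F_2$ that fits $\breve G_{t,N}$, has blocks of size $(N+1)^m$, and has rank at most $6(N+3)^m$.
\end{prop}
\begin{proof}
We index the rows and columns of each block by the monomials $f,g\in R_N$. For vertices $u=(i,\omega)$ and $v=(j,\omega')$, we put
$$M_{uv}(f,g):=\lambda(fg)+\omega(fg\,e_{ij})+\omega'(fg\,e_{ij}).$$
If $u=v$, then the last two terms cancel, so $M_{vv}$ is a permutation matrix. If $u$ and $v$ are distinguishable, then $M_{uv}=0$ by \eqref{eq.dist} with $\gamma=fg$. Thus, $M$ fits $\breve G_{t,N}$.

To estimate the rank, we write $M=M'+M''$, where
$$M'_{uv}(f,g):=\lambda(fg)+\omega(fg\,e_{ij}),\qquad M''_{uv}(f,g):=\omega'(fg\,e_{ij}).$$
For a row index $(u,f)$, define a linear functional $\ell_{u,f}$ on $(R_{N+2})^3$ by
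$$\ell_{u,f}(g_0,g_1,g_2):=\lambda(fg_0)+\omega\bigl(f\,(g_0,\;z_ig_0+g_1,\;z_i^2g_0+z_ig_1+g_2)\bigr).$$
The argument of $\omega$ lies in $(R_{2N+4})^3=Y$, so this is well defined. With a column index $(v,g)$ we associate the vector $(g,z_jg,z_j^2g)\in(R_{N+2})^3$. By the definition of $e_{ij}$,
$$M'_{uv}(f,g)=\ell_{u,f}(g,z_jg,z_j^2g).$$
So, $M'$ factors through a space of dimension $3(N+3)^m$. Since $e_{ij}=e_{ji}$, the transpose of $M''$ has the same form as $M'$ without the term $\lambda$. Therefore, it has rank at most $3(N+3)^m$ as well.
\end{proof}

The point of the proof is that a single space $R_{N+2}$ contains the multiples of $R_N$ by all the $z_j$ and $z_j^2$, while being only slightly larger than $R_N$. Boxes of monomials are used for the same purpose in the interference alignment of Cadambe and Jafar \cite{CJ08}.

\begin{thm}\label{T.main}
For all $t\ge2$ and $N\in\N$, the graphs $G_{t,N}$ and $\breve G_{t,N}$ are quantum isomorphic. They satisfy
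$$\Theta(G_{t,N})=\Theta^*(G_{t,N})=\alpha^*(\breve G_{t,N})=\Theta^*(\breve G_{t,N})=t$$
and
$$\Theta(\breve G_{t,N})\le6\left(\frac{N+3}{N+1}\right)^m,\qquad m=2\lceil\log_2t\rceil.$$
In particular, $\Theta(\breve G_{t,N})<7$ for $N\ge13m$.
\end{thm}
\begin{proof}
The quantum isomorphism and the equalities follow from Proposition~\ref{P.twist} and \eqref{eq.sandwich}. The inequality follows from Proposition~\ref{P.rank} and Lemma~\ref{L.Haemers}. For $N\ge13m$, its right-hand side is less than $6\exp(2/13)<7$.
\end{proof}

\begin{cor}
There is no function $\varphi$ such that $\Theta^*(G)\le\varphi(\Theta(G))$ for all graphs $G$ and $\varphi$ is bounded on bounded intervals. More precisely, for every $\varepsilon>0$, the capacity $\Theta^*$ is unbounded on the class of graphs with $\Theta\le6+\varepsilon$.
\end{cor}
\begin{proof}
For a given $t$, take $N$ large enough in Theorem~\ref{T.main}.
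\end{proof}

\begin{rem}
For $N=13m$, the graphs have $t\cdot2^{3(26m+5)^m}$ vertices, which is $\exp(t^{O(\log\log t)})$.
\end{rem}

\begin{rem}
In the statement about quantum isomorphic pairs, the constant $7$ cannot be replaced by $4$. Quantum isomorphic graphs have quantum isomorphic complements, and these admit the same number of homomorphisms from every planar graph \cite{MR20}. Since $K_4$ is planar, a graph that is quantum isomorphic to one with $\alpha\ge4$ also has $\alpha\ge4$. The optimal constant thus lies between $4$ and $6$. We do not know its value.
\end{rem}

\subsection{A channel}

The ordinary capacity of a channel, where a vanishing error is allowed, is an upper bound on its zero-error capacity with entanglement. Our graphs come from channels for which this bound is attained.

\begin{prop}
For every $t\ge2$, there is a discrete memoryless channel whose zero-error capacity is less than $\log_27$ bits, while its entanglement-assisted zero-error capacity and its ordinary capacity are both equal to $\log_2t$ bits.
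\end{prop}
\begin{proof}
The inputs are the vertices of $\breve G:=\breve G_{t,13m}$. The outputs label the following sets of vertices. First, there are the $t$ fibres. Secondly, for all $i<j$, all non-zero $y\in Y_{ij}$ and all $s\in\F_2$, there is the set
$$\{(i,\omega)\mid\omega(y)+q_i(y)=s\}\cup\{(j,\omega')\mid\omega'(y)+q_j(y)=s+1\}.$$
By Definition~\ref{D.graphs}, each of these sets is a clique with $|Y|$ elements, and every edge of $\breve G$ lies in one of them. All spaces $Y_{ij}$ have the same size, so every vertex lies in the same number $r$ of these sets. Counting incidences, we see that there are $rt$ outputs.

On input $v$, the channel returns one of the $r$ outputs containing $v$ uniformly at random. Its confusability graph is $\breve G$, so the two zero-error capacities are given by Theorem~\ref{T.main}. The mutual information between input and output is the entropy of the output minus $\log_2r$. This is at most $\log_2t$, with equality for the uniform input.
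\end{proof}

\subsection{The role of the characteristic}

Over any field of characteristic other than two, Lemma~\ref{L.Haemers} gives no better bound than $t$. For the complex numbers, this is a consequence of \cite{LZ21}.

\begin{prop}
Let $M$ be a matrix over a field of characteristic different from two that fits $\breve G_{t,N}$ and has blocks of size $d$. Then $\rank M\ge td$.
\end{prop}
\begin{proof}
After multiplying each block row by an invertible matrix, we may assume that $M_{vv}=1$ for all $v$. The matrices $p_{i,\omega}$ have entries in $\Z[1/2]$, so we can regard them as matrices over the given field. Consider the $t\times t$ block matrix with blocks
$$X_{ij}:=\sum_{\omega,\omega'}M_{(i,\omega),(j,\omega')}\otimes p_{i,\omega}p_{j,\omega'}.$$
It is obtained from $M\otimes1_{l^2(\Gamma)}$ by multiplying from the left and from the right, so its rank is at most $|\Gamma|\rank M$. By Lemma~\ref{L.proj}(1), we have $X_{ii}=1$. For $i\ne j$, Lemma~\ref{L.proj}(2) shows that one of the two factors vanishes in each summand. Hence, $X$ is the identity matrix of size $td\,|\Gamma|$.
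\end{proof}

\section{Cube-like examples}
\label{sec.cube}

A graph is \emph{cube-like} if it is a Cayley graph of an elementary abelian $2$-group. Their anticommutative deformations were introduced in \cite[Section~7]{Gro22}. We now show that a classical twist of a cube-like graph can be cube-like again and have a much smaller capacity.

\begin{thm}\label{T.cube}
For every $t\ge2$, there are quantum isomorphic cube-like graphs $H$ and $\breve H$ such that
$$\alpha(H)\ge t,\qquad\alpha^*(\breve H)\ge t,\qquad\Theta(\breve H)<9.$$
\end{thm}
\begin{proof}
Put $N:=26m$ and let $\lambda$ be as in Section~\ref{secc.main}. For $i<j$, multiplication by $z_i+z_j$ is injective on $R$. So, there are linear functionals $\lambda_{ij}$ with $\lambda_{ij}((z_i+z_j)\gamma)=\lambda(\gamma)$ for all $\gamma\in R$. We take the corresponding $\psi$ from Lemma~\ref{L.psi} and define $\Gamma$, $b$ and $Y$ as in Section~\ref{secc.bichar}.

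The base graph has vertex set $\F_2^t$, and $\xi\xi'$ is an edge if $\xi+\xi'$ has exactly two non-zero coordinates. The standard basis vectors form a clique of size $t$. For $\xi\in\F_2^t$, we put
$$c_\xi:=\sum_i\xi_ic_i,\qquad\iota_\xi:=\iota_{c_\xi},\qquad q_\xi:=q_{c_\xi}.$$
If $\xi+\xi'$ has support $\{i,j\}$, then $c_\xi+c_{\xi'}=c_i+c_j$, and we put
$$Y_{\xi\xi'}:=\{\gamma(c_i+c_j)\mid\gamma\in R_{2N}\}.$$
Since $\gamma(c_i+c_j)=\gamma(z_i+z_j)e_{ij}$, Proposition~\ref{P.data} shows that these are twisting data and that
$$(q_\xi+q_{\xi'})\bigl(\gamma(c_i+c_j)\bigr)=\lambda_{ij}\bigl((z_i+z_j)\gamma\bigr)=\lambda(\gamma).$$

Let $H$ and $\breve H$ be the resulting graphs. In both of them, the type of a pair $(\xi,\omega),(\xi',\omega')$ depends only on $(\xi+\xi',\omega+\omega')$. So, they are Cayley graphs of $\F_2^t\oplus Y^*$. By Proposition~\ref{P.twist}, it only remains to bound $\Theta(\breve H)$.

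For $u=(\xi,\omega)$, $v=(\xi',\omega')$ and monomials $f,g\in R_N$, put
$$M_{uv}(f,g):=\lambda(fg)+\omega\bigl(fg\,(c_\xi+c_{\xi'})\bigr)+\omega'\bigl(fg\,(c_\xi+c_{\xi'})\bigr).$$
The diagonal blocks are permutation matrices and the blocks of distinguishable pairs vanish, so $M$ fits $\breve H$. The sum of the first two terms is the value of the linear functional
$$(g_0,h)\mapsto\lambda(fg_0)+\omega(fg_0c_\xi+fh),\qquad(g_0,h)\in R_N\oplus(R_{N+3})^3,$$
at the vector $(g,gc_{\xi'})$. The functional depends only on $(u,f)$ and the vector only on $(v,g)$. Hence, this part of $M$ has rank at most $4(N+4)^m$. By symmetry, so has the third term. Lemma~\ref{L.Haemers} now gives
\[\Theta(\breve H)\le8\left(\frac{N+4}{N+1}\right)^m<8\exp(3/26)<9.\qedhere\]
\end{proof}

\end{document}
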